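\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fw}{\mathfrak w}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\let\Re\undefined
\DeclareMathOperator{\Re}{Re}
\let\Im\undefined
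\DeclareMathOperator{\Im}{Im}

\begin{document}

\title{The law of the Liouville quantum gravity area of the disk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the law of the total $\gamma$-Liouville quantum gravity area of the unit disk for the zero boundary Gaussian free field, for every $\gamma\in(0,2]$. Its Laplace transform is a connection coefficient of the generalized Mathieu equation, and its moments are explicit sums over partitions. For $\gamma<2$ we allow a log singularity at the center, and so obtain the one-point function of Liouville theory with Dirichlet boundary conditions, which are not conformally invariant. As an application, we identify up to translation the limiting law of the maximum of the two-dimensional discrete Gaussian free field in a disk. The proof uses a boundary condition between Dirichlet and Neumann, for which second order Ward identities are solved by Jack polynomials.
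\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The area measure of \emph{Liouville quantum gravity (LQG)} is the exponential of the Gaussian free field (GFF). The most basic random variable of the theory is the total area of the unit disk when the field has zero boundary values \cite{DS}. At the critical parameter, the same variable governs the maximum of the discrete GFF \cite{BDZ,BL}.

\emph{Liouville conformal field theory (LCFT)} has produced many exact laws for LQG areas and lengths. On the sphere the basic result is the DOZZ formula \cite{KRV-dozz}. On the disk with free boundary conditions, the one-point function was found in \cite{Remy,ARS}. Ang \cite{Ang} then derived the boundary BPZ equations from the quantum zipper, these led to the remaining structure constants \cite{ARSZ}, and the bootstrap for surfaces with boundary is carried out in \cite{GRW}. All of this rests on conformal invariance of the boundary condition. Zero boundary values are not preserved by the LQG coordinate change, so neither the zipper nor the BPZ equations apply to them. To our knowledge the law of the area with zero boundary values was not known for any $\gamma$, although its right tail is understood \cite{RV-tail,Wong}.

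In this paper we compute this law for all $\gamma\in(0,2]$; see Theorems~\ref{thm-laplace} and~\ref{thm-moments} and Corollary~\ref{cor-critical}. It is not a product of gamma functions. It is given by the ordinary differential equation which physicists attach to the integrable structure of Liouville theory.

\subsection{Liouville quantum gravity with zero boundary values}

Let $h$ be the zero boundary GFF on the unit disk $\D$, with covariance $\log|1-z\ol w|-\log|z-w|$. For $\gamma\in(0,2)$ let $\cA_h(dz)=\lim_{\eps\to0}\eps^{\gamma^2/2}e^{\gamma h_\eps(z)}d^2z$, where $h_\eps$ is the circle average. Let $Q=\frac\gamma2+\frac2\gamma$ and $\alpha<Q$. We study
\[A=\int_\D|z|^{-\gamma\alpha}\,\cA_h(dz).\]
For $\alpha=0$ this is the quantum area of $\D$. By Girsanov's theorem, $\E[e^{-\mu A}]$ is the one-point function of Liouville theory on $\D$ with Dirichlet boundary conditions, cosmological constant $\mu$ and an insertion $e^{\alpha h(0)}$. We use throughout the parameters
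\begin{equation}\label{eq-params}
g=\frac{\gamma^2}4,\qquad \nu=\frac\gamma2(Q-\alpha),\qquad s=\frac\nu g,\qquad C_\gamma=\frac{\pi\Gamma(g)}{\Gamma(1-g)}.
\end{equation}

\subsection{The law of the area}

For $g,\nu,\Lambda>0$ consider the \emph{generalized Mathieu equation}
\begin{equation}\label{eq-ode}
\Psi''(y)=\Big(\frac{\nu^2}4+e^y+\Lambda e^{-gy}\Big)\Psi(y),\qquad y\in\R.
\end{equation}
Let $K$ and $I$ denote the modified Bessel functions. Let $\Psi$ be the unique solution with $\Psi(y)\sim2K_{\nu/g}(2g^{-1}\sqrt\Lambda\,e^{-gy/2})$ as $y\to-\infty$, and define
\begin{equation}\label{eq-W}
W_{g,\nu}(\Lambda)=\lim_{y\to+\infty}\frac{\Psi(y)}{I_\nu(2e^{y/2})}.
\end{equation}
By the Liouville--Green estimates \cite[Chapter 6]{Olver}, the limit is finite and is continuous in $(g,\nu,\Lambda)$. It is the Wronskian of the two suitably normalized solutions which decay at $-\infty$ and at $+\infty$.

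\begin{theorem}\label{thm-laplace}
For $\gamma\in(0,2)$, $\alpha<Q$ and $\mu>0$,
\[\E[e^{-\mu A}]=\frac{\Lambda^{s/2}\,W_{g,\nu}(\Lambda)}{g^s\,\Gamma(s)\Gamma(1+\nu)},\qquad\text{where }\Lambda=g^2C_\gamma\,\mu.\]
\end{theorem}

The theorem has an equivalent form in terms of moments. For the box in row $i$ and column $j$ of a Young diagram, let $c(\square)=(j-1)+g(i-1)$. For a partition $\lambda$, set
\begin{equation}\label{eq-omega}
\omega_\lambda(t)=\prod_{\square\in\lambda}\frac{(c(\square)-gt)\,(c(\square)+\nu-gt)}{(c(\square)+1+g-gt)\,(c(\square)+1+g+\nu-gt)},
\end{equation}
and define
\begin{equation}\label{eq-N0}
N_0(t)=C_\gamma^t\,\frac{\Gamma(1-gt)\,\Gamma(1+\nu-gt)\,\Gamma(s-t)}{\Gamma(1+\nu)\,\Gamma(s)}.
\end{equation}

\begin{theorem}\label{thm-moments}
For $\gamma\in(0,2)$, $\alpha<Q$ and $\Re t<\min(1/g,s)$,
\[\E[A^t]=N_0(t)\sum_\lambda\omega_\lambda(t).\]
The sum is over all partitions, including the empty one, and converges absolutely.
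\end{theorem}

\begin{remark}
Here are two checks. At $t=1$ only partitions with one row contribute. Gauss' summation formula gives $\pi\Gamma(\nu-g)\Gamma(1+2g)/\Gamma(1+\nu+g)$, which is $\int_\D|z|^{-\gamma\alpha}(1-|z|^2)^{2g}d^2z$. At $t=1/g$ only partitions with one column contribute. For $\alpha=0$ the residue there corresponds to the tail $\frac{C_\gamma^{1/g}}{(1+2/g)\Gamma(1/g)}x^{-1/g}$ for $\P[A>x]$, in agreement with \cite{RV-tail}.
\end{remark}

\subsection{The critical case and the maximum of the discrete GFF}

As $\gamma\uparrow2$, the measures $\cA_h/(2-\gamma)$ converge in probability to a measure $\cA^{\mathrm{crit}}_h$, which is twice the derivative martingale measure \cite{APS}.

Let $D_n$ be the set of $x\in\Z^2$ such that $x/n$ is at $\ell^\infty$-distance greater than $1/n$ from $\D^c$. Let $h^n$ be the discrete GFF on $D_n$, whose covariance is the Green function of simple random walk killed on leaving $D_n$. Let $m_n=2\sqrt{2/\pi}\,(\log n-\frac38\log\log n)$. Extending work of Bramson, Ding and Zeitouni \cite{BDZ}, Biskup and Louidor \cite{BL} proved that for some constant $c_*>0$,
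\begin{equation}\label{eq-BL}
\lim_{n\to\infty}\P[\max h^n\le m_n+x]=\E\big[\exp\big(-c_*e^{-\sqrt{2\pi}\,x}\cA^{\mathrm{crit}}_h(\D)\big)\big].
\end{equation}
We evaluate the right hand side.

\begin{corollary}\label{cor-critical}
For $\mu>0$ we have $\E[\exp(-\mu\cA^{\mathrm{crit}}_h(\D))]=\frac12\pi\mu\,W_{1,2}(\pi\mu)$. Consequently there is $x_0\in\R$ such that for all $x\in\R$,
\[\lim_{n\to\infty}\P[\max h^n\le m_n+x]=\tfrac12\Lambda\,W_{1,2}(\Lambda),\qquad\text{where }\Lambda=e^{-\sqrt{2\pi}(x-x_0)}.\]
\end{corollary}

For $(g,\nu)=(1,2)$, a translation turns~\eqref{eq-ode} into the modified Mathieu equation $\Psi''=(1+2\sqrt\Lambda\cosh y)\Psi$. We do not determine the constant $x_0$.

\subsection{A solvable boundary condition between Dirichlet and Neumann}

Let $\xi_1,\xi_2,\dots$ be standard complex Gaussians independent of $h$, and let
\[\fh(z)=\sum_{j\ge1}j^{-1/2}(\xi_jz^j+\ol\xi_j\ol z^j).\]
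This is a harmonic function with covariance $-2\log|1-z\ol w|$, and $h+\fh$ is a free boundary GFF. We instead work with $h+\frac12\fh$. Set
\begin{equation}\label{eq-M}
\cM(dz)=|z|^{-\gamma\alpha}e^{\frac\gamma2\fh(z)}\cA_h(dz),\qquad M=\cM(\D).
\end{equation}
Let $P_\lambda$ and $Q_\lambda$ be the dual bases of Jack symmetric functions with parameter $-1/g$; see Section~\ref{subsec-jack}. For $\tau(z)=\sum_{j\ge1}\tau_jz^j$, write $P_\lambda[\tau]$ and $Q_\lambda[\tau]$ for their values when the $j$th power sum is set equal to $-j\tau_j/g$.

\begin{theorem}\label{thm-half}
Let $\gamma\in(0,2)$, $\alpha<Q$ and $t<0$.
\begin{enumerate}
\item[(i)] We have $\E[M^t]=N_0(t)$. That is, $M$ has the law of $C_\gamma G_1^{-g}G_{1+\nu}^{-g}G_s^{-1}$, where the $G$'s are independent gamma variables with the indicated shape parameters.
\item[(ii)] If $g$ is irrational and $\tau$ is holomorphic near $\ol\D$ with $\tau(0)=0$, then
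\[\E\Big[\Big(\int_\D e^{2\Re\tau}d\cM\Big)^t\Big]=N_0(t)\sum_{d\ge0}\sum_{|\lambda|=d}\omega_\lambda(t)\,Q_\lambda[\tau]\,\ol{P_\lambda[\tau]}.\]
\end{enumerate}
\end{theorem}

Part (ii) encodes the whole Wiener chaos expansion of $\E[M^t\mid\fh]$. So it describes how the area depends on arbitrary boundary values. The Laplace transform of the area given the boundary values is the eigenfunction of the Liouville Hamiltonian on which the conformal bootstrap is built \cite{GKRV}.

We now sketch the proof. Write $a=-\gamma\alpha/2$ and $k=-g$. For a positive integer $n$, the moment $\E[M^n]$ is the integral over $\D^n$ of
\begin{equation}\label{eq-rho}
\rho=\prod_i|z_i|^{2a}\prod_{i<l}|z_i-z_l|^{4k}\prod_{i,j}(1-z_i\ol z_j)^{-k}.
\end{equation}
The factor $\frac12$ in $h+\frac12\fh$ makes the last product the Cauchy kernel for the Jack polynomials. Because of this, two second order differential operators can be moved from the variables $z_i$ to the variables $\ol z_i$ by integration by parts. Only finitely many positive moments exist, so we perform this integration by parts for the measure $\cM$ itself, with a negative real number $t$ in place of $n$. The resulting Ward identities show that the Jack polynomials are orthogonal and give their norms up to the factor $\E[M^t]$. The asymptotics of these norms yield a shift equation for $\E[M^t]$. Finally, removing $\fh$ amounts to multiplying $\rho$ by a second Cauchy kernel, which produces the sum over partitions.

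\subsection{Earlier work and outlook}

\subsubsection{Related formulas and methods}
The link between Wronskians and the Baxter $Q$-functions of conformal field theory is due to Dorey and Tateo \cite{DT} and Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ}. Al.~Zamolodchikov \cite{Zam} proposed~\eqref{eq-ode} for Liouville theory, and such Wronskians were proposed as amplitudes of integrable boundary conditions by Fateev and Lukyanov \cite{FL}. Dirichlet conditions are known in physics to be integrable \cite{GZ}. Theorem~\ref{thm-laplace} can be viewed as a rigorous instance of this correspondence. Sums of the form in Theorem~\ref{thm-moments} were obtained for two-component log gases on the circle by Fendley, Lesage and Saleur \cite{FLS}, and appear in the replica computation of Cao and Le~Doussal \cite{CLD}. For $k=\frac12$ and $a=0$, outside our range, \eqref{eq-rho} is an eigenvalue density of Killip and Kozhan \cite{KK}.

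The operators we use are standard in the theory of Jack polynomials \cite{Mac,BF}. Deriving Ward identities by Gaussian integration by parts and symmetrization follows \cite{KRV-local}. Extracting a shift equation from an insertion approaching the boundary is the strategy of \cite{Remy}. We do not use any exact formula from LCFT as an input.

\subsubsection{Open questions}
The area of another simply connected domain corresponds to nonzero boundary values on $\D$, so Theorem~\ref{thm-half}~(ii) determines its law in principle. We do not know whether the answer simplifies for any other domain, such as the square. Next, the variable $G_s^{-1}$ also appears in the law of the area given the boundary length for the free boundary field, where it comes from the mating of trees \cite{ARS}. Is there an explanation of Theorem~\ref{thm-half} along the lines of \cite{Ang}?

\medskip
\noindent\textbf{Organization of the paper.}
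Section~\ref{sec-prelim} collects facts about LQG measures and Jack polynomials. We prove the Ward identities in Section~\ref{sec-ward} and Theorem~\ref{thm-half} in Section~\ref{sec-half}. In Section~\ref{sec-zero} we pass to zero boundary values and prove the remaining results.

\section{Preliminaries}\label{sec-prelim}

Fix $\gamma\in(0,2)$, $\alpha<Q$ and $t<0$. Recall that $k=-g$ and $a=-\gamma\alpha/2$, so that $\nu=a+1-k$. Constants $C$ may change from line to line.

\subsection{The LQG measure}\label{subsec-lqg}

We use the following standard facts; see \cite{DS,BP,DKRV}.
\begin{enumerate}
\item[(F1)] For a conformal automorphism $\varphi$ of $\D$, the image of $|\varphi'|^{2+2g}\cA_h$ under $\varphi$ has the law of $\cA_h$. Also $\E[\cA_h(dz)]=(1-|z|^2)^{2g}d^2z$.
\item[(F2)] The measure $\cA_h$ has no atoms. The mass of an open set with closure in $\D$ has finite moments of every order $q\in(-\infty,1/g)$. The mollified measures converge in probability, and their negative moments are uniformly bounded.
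\item[(F3)] For $\beta<Q$ and small $q>0$, the $q$th moment of $\int_{|z|<\eps}|z|^{-\gamma\beta}d\cA_h$ is bounded by a positive power of $\eps$, locally uniformly in $\gamma$.
\item[(F4)] For $1\le q<1/g$, every arc $J$ and every $r<1$,
\[\Big\|(1-r^2)^g\int_Je^{\frac\gamma2\fh(re^{i\theta})}d\theta\Big\|_{L^q}\le C|J|^{1-g(q-1)}.\]
\item[(F5)] On compact subsets of $\D$, the measure $\cA_h$ is continuous in probability in $\gamma$.
\end{enumerate}

The measure $\cM$ is the multiplicative chaos of the field $X=h+\frac12\fh$, which has covariance $-\log|z-w|+\frac12\log|1-z\ol w|$. Its intensity is $\rho_1(z)=|z|^{2a}(1-|z|^2)^g$. Girsanov's theorem gives
\begin{equation}\label{eq-girsanov}
\E\int F(z,\cM)\,\cM(dz)=\int\rho_1(z)\,\E\big[F(z,\mathsf K(z,\cdot)\cM)\big]d^2z,\qquad \mathsf K(z,w)=\frac{|1-z\ol w|^{2g}}{|z-w|^{4g}}.
\end{equation}
By (F2), $A$ and $M$ have negative moments of all orders, locally uniformly in $\gamma$. They are finite and continuous in probability in $\gamma$: use (F5) in the bulk, (F3) near $0$, and first moments near $\partial\D$.

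\subsection{Statistics of a non-integer number of points}

\begin{definition}
A \emph{statistic} is a sequence of symmetric functions of $n\ge0$ distinct points of $\D$ of the form
\[S(z_1,\dots,z_n)=\sum_{r=0}^R\ \sum_{i_1,\dots,i_r\text{ distinct}}K_r(z_{i_1},\dots,z_{i_r}),\]
where $R$ and the \emph{kernels} $K_r$ do not depend on $n$. When the terms are absolutely integrable, we set
\[\langle S\rangle=\sum_{r=0}^Rt(t-1)\cdots(t-r+1)\,\E\Big[M^{t-r}\int K_r\,d\cM^{\otimes r}\Big].\]
\end{definition}

Taking $n=0,1,2,\dots$ in turn shows that $S$ determines the symmetrizations of its kernels. Hence $\langle S\rangle$ is well defined and linear, and it respects every identity between statistics which holds for all $n$. It is finite when the kernels are bounded. Products of statistics are statistics. We write $\Sigma u=\sum_iu(z_i)$ and $p_j=\sum_iz_i^j$, and we set $N(t)=\langle1\rangle=\E[M^t]$.

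For a bounded function $u$ with $\sup|\Im u|<\pi/2$, let $\langle S\rangle_u$ be defined with $e^u\cM$ in place of $\cM$. The total mass of $e^u\cM$ has real part at least a constant times $M$. So $\langle S\rangle_u$ is holomorphic in $u$ when $S$ has bounded kernels. In the product $S\cdot\Sigma u'$, the new index either equals one of $i_1,\dots,i_r$ or differs from all of them. This gives
\begin{equation}\label{eq-derivative}
\frac d{d\eps}\Big|_{\eps=0}\langle S\rangle_{u+\eps u'}=\langle S\cdot\Sigma u'\rangle_u,\qquad\text{and for }u'=1,\qquad\langle nS\rangle=t\langle S\rangle.
\end{equation}

\subsection{Jack polynomials}\label{subsec-jack}

In this section $g$ is irrational. Let $P_\lambda$ and $Q_\lambda$ be the Jack symmetric functions with parameter $1/k$ \cite[Section VI.10]{Mac}. They are proportional to each other, and their coefficients are rational in $k$ with poles only at rational points. Define
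\[D_j=\sum_iz_i^j\partial_i^2+2k\sum_{i\ne l}\frac{z_i^j}{z_i-z_l}\partial_i,\qquad E_j=\sum_iz_i^j\partial_i,\qquad\text{where }\partial_i=\partial/\partial z_i.\]
We need the following facts from \cite{Mac}. The function $P_\lambda$ is the monomial symmetric function $m_\lambda$ plus lower terms in dominance order. In $n$ variables, $D_2P_\lambda=2\sum_{\square\in\lambda}(c(\square)+k(n-1))P_\lambda$. The Cauchy identity and the Pieri rule read
\begin{equation}\label{eq-cauchy}
\Pi(z,w):=\prod_{i,j}(1-z_iw_j)^{-k}=\sum_\lambda Q_\lambda(z)P_\lambda(w),\qquad p_1P_\kappa=\sum_{\lambda=\kappa+\square}\psi_{\lambda/\kappa}P_\lambda,
\end{equation}
where $\psi_{\lambda/\kappa}\neq0$. When $w$ is a single variable, $\Pi=\sum_jQ_{(j)}(z)w^j$.

Let $\fw=\prod_iz_i^a\prod_{i<l}(z_i-z_l)^{2k}$, so that $\rho=\fw\,\ol\fw\,\Pi(z,\ol z)$. Define
\begin{gather*}
\cD_jf=\fw^{-1}\sum_i\partial_i(z_i^j\fw\,\partial_if)=D_jf+(a+j)E_{j-1}f,\\
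E^*f=\fw^{-1}\sum_i\partial_i(z_i^2\fw f)=E_2f+(2kn+\nu+1-k)p_1f,\\
\cR=\cD_3+(1-k)E^*+kn(kn+\nu)p_1.
\end{gather*}

\begin{lemma}\label{lem-jack}
In $n$ variables, writing $c$ for the value of $c(\square)$ at the box $\lambda/\kappa$,
\begin{align}
\cD_1Q_\lambda&=\sum_{\kappa=\lambda-\square}(c+kn)(c+kn+\nu)\,\psi_{\lambda/\kappa}Q_\kappa,\label{eq-lower}\\
\cR P_\kappa&=\sum_{\lambda=\kappa+\square}(c+kn+1-k)(c+kn+1-k+\nu)\,\psi_{\lambda/\kappa}P_\lambda.\label{eq-raise}
\end{align}
If $z$ and $w$ each consist of $n$ variables, then
\begin{equation}\label{eq-kernel}
\cD_2^z\Pi=\cD_2^w\Pi,\qquad\cD_1^z\Pi=\big(\cD_3-(1-k)E_2+kn(kn+\nu)p_1\big)^w\Pi.
\end{equation}
\end{lemma}
\begin{proof}
For a polynomial $\phi$, let $U[\phi]$ be the operator $P_\kappa\mapsto\sum_\lambda\phi(c)\psi_{\lambda/\kappa}P_\lambda$. Then $U[1]=p_1$ and $[D_2,U[\phi]]=2U[(c+k(n-1))\phi]$. Direct computation gives
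\[[D_2,p_1]=2E_2+2k(n-1)p_1,\qquad[D_2,E_2]=2D_3+2(1-k(n-1))E_2,\qquad[E_0,D_2]=2D_1.\]
The first two identities give
\[E_2=U[c],\qquad E^*=U[c+2kn+\nu+1-k],\qquad\cD_3=U[c(c+2kn+\nu+1-k)].\]
This proves~\eqref{eq-raise}. It also shows that the last operator in~\eqref{eq-kernel} is $U[(c+kn)(c+kn+\nu)]$.

If $z$ has $n$ variables and $w$ has any number of variables, differentiation gives $E_0^z\Pi=(E_2+knp_1)^w\Pi$. Comparing coefficients of $P_\lambda(w)$, we get $E_0Q_\lambda=\sum_\kappa(c+kn)\psi_{\lambda/\kappa}Q_\kappa$. The third commutator and $\cD_1=D_1+(a+1)E_0$ then give~\eqref{eq-lower}. Finally $\cD_2$ is diagonal in the Jack basis, so both identities in~\eqref{eq-kernel} follow from the Cauchy identity.
\end{proof}

\section{Ward identities}\label{sec-ward}

The goal of this section is to prove the following. For a symmetric function $f$ with real coefficients, $f$ and $\ol f=f(\ol z_1,\dots,\ol z_n)$ are statistics with bounded kernels.

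\begin{proposition}\label{prop-ward}
Suppose $g$ is irrational. For symmetric functions $f_1,f_2$ with real coefficients,
\[\langle(\cD_2f_1)\,\ol{f_2}\rangle=\langle f_1\,\ol{\cD_2f_2}\rangle,\qquad\langle(\cD_1f_1)\,\ol{f_2}\rangle=\langle f_1\,\ol{\cR f_2}\rangle.\]
\end{proposition}

We first justify integration by parts away from $\partial\D$, then prove an estimate which allows us to approach the boundary.

\subsection{Integration by parts in the bulk}

Let $\ell_i=\partial_i\log\Pi(z,\ol z)=k\sum_j\ol z_j/(1-z_i\ol z_j)$, where the sum includes $j=i$. For functions $V_i$ of $z_1,\dots,z_n$,
\begin{equation}\label{eq-div}
\rho^{-1}\sum_i\partial_i(\rho V_i)=\sum_i\Big(\partial_iV_i+\Big(\frac a{z_i}+\ell_i\Big)V_i\Big)+k\sum_{i\ne l}\frac{V_i-V_l}{z_i-z_l}.
\end{equation}

\begin{lemma}\label{lem-ibp}
Let $v\in C_c^\infty(\D)$ satisfy $v(0)=0$. Let $S$ be a finite product of statistics $\Sigma u$ with $u\in C^1(\ol\D)$. Then
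$\langle\rho^{-1}\sum_i\partial_i(\rho\,v(z_i)S)\rangle=0$. The same holds with $\ol\partial_i$ in place of $\partial_i$.
\end{lemma}
\begin{proof}
By~\eqref{eq-div} the statistic in question has bounded kernels. It suffices to show that for real $u\in C^1(\ol\D)$,
\begin{equation}\label{eq-ibp-u}
\Big\langle\rho^{-1}\sum_i\partial_i(\rho\,v(z_i))+\Sigma(v\,\partial u)\Big\rangle_u=0.
\end{equation}
Indeed, we may then differentiate repeatedly at $u=0$ using~\eqref{eq-derivative}, and extend to complex $u$ by multilinearity. The statement for $\ol\partial_i$ follows by conjugation.

Suppose first that $v$ is supported in the interior of a compact annulus $U\subset\D\setminus\{0\}$. Let $X_\eps$ be the convolution of $X$ with a smooth radial mollifier supported in $B_\eps(0)$. On $U$ its covariance is
\[C_\eps(z,w)=\kappa_\eps(z-w)+\tfrac12\log|1-z\ol w|.\]
Here $\kappa_\eps$ is radial, $|\nabla\kappa_\eps(x)|\le1/|x|$, and $\kappa_\eps(x)=-\log|x|$ for $|x|>2\eps$. Let $\cM_\eps$ be the measure on $U$ with density $\rho_1e^ue^{\gamma X_\eps-\frac{\gamma^2}2\E X_\eps^2}$, and let $M_\eps$ be its mass. The function
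\[\Phi_\eps(z)=\E\Big[\Big(\int e^{\gamma^2C_\eps(z,w)}\cM_\eps(dw)\Big)^{t-1}\Big]\]
is smooth, so $\int\partial(v\rho_1e^u\Phi_\eps)\,d^2z=0$. We expand the derivative and apply Girsanov's theorem to get
\begin{multline*}
\E\Big[M_\eps^{t-1}\int(\partial v+v\,\partial u+v\,\partial\log\rho_1)\,d\cM_\eps\Big]\\
+(t-1)\,\E\Big[M_\eps^{t-2}\iint\Big(\frac{k\,v(z)\ol w}{1-z\ol w}+\frac{\gamma^2}2(v(z)-v(w))\,\partial\kappa_\eps(z-w)\Big)\cM_\eps(dz)\cM_\eps(dw)\Big]=0.
\end{multline*}
In the last term we symmetrized in $z$ and $w$, using that $\partial\kappa_\eps$ is odd. The resulting kernel is bounded uniformly in $\eps$, and it equals $k(v(z)-v(w))/(z-w)$ when $|z-w|>2\eps$. Since $\cM\otimes\cM$ does not charge the diagonal, (F2) lets us send $\eps\to0$. We then let $U$ increase to $\D\setminus\{0\}$ by dominated convergence. Multiplying by $t$ gives~\eqref{eq-ibp-u}.

For general $v$, multiply $v$ by a smooth cutoff vanishing on $B_\eps(0)$ and equal to $1$ outside $B_{2\eps}(0)$. Since $v(0)=0$, these functions are uniformly Lipschitz and bounded by $C|z|$. So the kernels stay bounded, and dominated convergence applies.
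\end{proof}

\subsection{An estimate near the boundary}

\begin{lemma}\label{lem-boundary}
We have
\[\E\Big[M^{t-2}\iint\frac{\cM(dz)\,\cM(dw)}{(1-|z|)\,|1-z\ol w|}\Big]<\infty.\]
\end{lemma}
\begin{proof}
Let $\wt\cM=(1-|z|)^{-1}\cM$. For an arc $J$ of length $L\le\frac12$, let $B_J=\{z:1-|z|\le L,\ z/|z|\in J\}$. We first show that for $1\le q<1/g$,
\begin{equation}\label{eq-box}
\|\wt\cM(B_J)\|_{L^q}\le CL^{1+2g-gq}.
\end{equation}
For dyadic $\delta\le 2L$, cover $B_J\cap\{\delta/2<1-|z|\le\delta\}$ by squares $T$ of a grid of mesh $\delta/100$. By (F1) and (F2), $\|\cA_h(T)\|_{L^q}\le C\delta^{2+2g}$. Since $e^{\frac\gamma2\fh}$ is subharmonic, its supremum on $T$ is at most $C\delta^{-2}$ times its integral over the concentric square of twice the size. Apply Minkowski's inequality given $\fh$, and then (F4). The $\cM$-mass of the layer has $L^q$ norm at most
\[C\delta^{2+2g}\cdot\delta^{-2}\cdot\delta^{1-g}L^{1-g(q-1)}=C\delta^{1+g}L^{1-g(q-1)}.\]
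Dividing by $\delta$ and summing over $\delta$ gives~\eqref{eq-box}.

If $|1-z\ol w|$ is at most a small multiple of $L$, then $z$ and $w$ lie in a common box $B_J$ from a family of $O(1/L)$ arcs of length $L$. So the double integral is at most
\[C\,\wt\cM(\D)M+C\sum_{L\text{ dyadic}}L^{-1}\sum_J\wt\cM(B_J)\,\cM(B_J).\]
The first term has a finite contribution, by~\eqref{eq-box} and H\"older's inequality. For $1<q<2$ we have $\cM(B_J)\le M^{2-q}(L\wt\cM(B_J))^{q-1}$. Let $q<q'<1/g$. By H\"older's inequality and~\eqref{eq-box}, the second term contributes at most
\[C\sum_LL^{q-2}\sum_J\E\big[M^{t-q}\wt\cM(B_J)^q\big]\le C\sum_LL^{q(2+2g)-gqq'-3}.\]
The exponent equals $1$ at $q=q'=2$, and it equals $1/g-1>0$ at $q=q'=1/g$. Hence the sum converges when $q$ and $q'$ are close enough to $\min(2,1/g)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-ward}}

For $j\ge1$ let
\[A_i^j=z_i^j(\partial_if_1-f_1\ell_i)\ol{f_2},\qquad B_i^j=\ol z_i^j(\ol{\partial_if_2}-\ol{f_2}\,\ol\ell_i)f_1.\]
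For the first identity we take $(A_i,B_i)=(A_i^2,B_i^2)$. For the second we take
$(A_i,B_i)=(A_i^1,\ B_i^3+(1-k)\ol z_i^2f_1\ol{f_2})$. For a function $\chi$ on $\D$, write $\chi_i=\chi(z_i)$ and
\[T[\chi]=\rho^{-1}\sum_i\big(\partial_i(\rho\chi_iA_i)-\ol\partial_i(\rho\chi_iB_i)\big).\]

\noindent\textbf{Step 1: Computation of $T[1]$.}
The product rule gives
\begin{align*}
\sum_i\partial_i\big(\fw z_i^j(\Pi\,\partial_if-f\,\partial_i\Pi)\big)&=\fw\,(\Pi\,\cD_jf-f\,\cD_j\Pi),\\
\sum_i\partial_i(\fw z_i^2\Pi f)&=\fw\,(fE_2\Pi+\Pi E^*f).
\end{align*}
We use these and their conjugates. By~\eqref{eq-kernel}, all terms in which $\Pi$ is differentiated cancel, apart from the multiple of $\ol p_1$ included in $\cR$. Thus $T[1]=(\cD_2f_1)\ol{f_2}-f_1\ol{\cD_2f_2}$ in the first case, and $T[1]=(\cD_1f_1)\ol{f_2}-f_1\ol{\cR f_2}$ in the second. It remains to show $\langle T[1]\rangle=0$.

\medskip
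\noindent\textbf{Step 2: The identity with a cutoff.}
Let $\chi_0$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $\chi(z)=\chi_0((1-|z|^2)/\delta)$. We have
\[\partial_if_1=\sum_jjz_i^{j-1}\frac{\partial f_1}{\partial p_j},\qquad\ell_i=k\sum_{j\ge1}z_i^{j-1}\ol p_j.\]
So $\chi_iA_i$ and $\chi_iB_i$ are sums of terms $v(z_i)S$ as in Lemma~\ref{lem-ibp}. The corresponding series of kernels converge geometrically, since $\chi$ has compact support. Therefore $\langle T[\chi]\rangle=0$.

\medskip
\noindent\textbf{Step 3: Removing the cutoff.}
Write $d_{ij}=|1-z_i\ol z_j|^{-1}$, so that $d_{ij}\le2d_{ii}$. Uniformly in $\delta$,
\begin{equation}\label{eq-chi}
|\nabla\chi(z_i)|\le Cd_{ii},\qquad\frac{|\chi_i-\chi_l|}{|z_i-z_l|}\le Cd_{il}.
\end{equation}
For the second bound, the quotient is at most $C/(\delta+|z_i-z_l|)$, and it vanishes unless $|1-z_i\ol z_l|\le2\delta+|z_i-z_l|$. Also, for a fixed polynomial $F$, the difference quotient of $\zeta\mapsto F(\zeta)/(1-\zeta\ol z_j)$ between $z_i$ and $z_l$ is at most $Cd_{ij}d_{lj}$.

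Now expand $T[\chi]$ using~\eqref{eq-div} and its conjugate, separating equal and distinct indices. By the bounds above, each resulting kernel is at most a constant times a product of at most two factors $d_{ij}$. When there are two factors, they share an index. Hence each kernel is bounded by $Cd_{ii}$ or by $Cd_{ii}d_{il}$ with $i\ne l$, unless both factors are $d_{ii}$.

Terms of this last kind arise only from the part $k\ol z_i/(1-|z_i|^2)$ of $\ell_i$ in
\[-f_1\ol{f_2}\,z_i^j\big(\chi_i(\partial_i\ell_i+\ell_i^2)+\ell_i\,\partial\chi(z_i)\big),\]
and from the analogous expression for $B_i$. Since $\chi$ is radial, $A_i^j$ contributes $f_1\ol{f_2}\,z_i^j\ol z_i^2\,b(|z_i|)$ and $B_i^j$ contributes $f_1\ol{f_2}\,\ol z_i^jz_i^2\,b(|z_i|)$. The function $b$ is the same in both, and $|b(|z_i|)|\le Cd_{ii}^2$. In the first case these contributions cancel. In the second case their difference contains the factor
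\[z_i\ol z_i^2-\ol z_i^3z_i^2=z_i\ol z_i^2(1-|z_i|^2),\]
so it is bounded by $Cd_{ii}$.

Multiplication by polynomials in the $p_j$ and $\ol p_j$ preserves these bounds. Thus Lemma~\ref{lem-boundary} provides an integrable majorant for all the kernels, uniformly in $\delta$. As $\delta\to0$ the kernels converge pointwise to kernels of $T[1]$. We conclude that $\langle T[1]\rangle=0$. \qed

\section{The law of the mass of $\cM$}\label{sec-half}

In this section we prove Theorem~\ref{thm-half}. Until its proof, we assume that $g$ is irrational.

\subsection{Orthogonality of the Jack polynomials}

\begin{proposition}\label{prop-orth}
For all partitions $\lambda$ and $\kappa$, we have $\langle Q_\lambda\,\ol{P_\kappa}\rangle=1_{\lambda=\kappa}\,N(t)\,\omega_\lambda(t)$.
\end{proposition}
\begin{proof}
By~\eqref{eq-derivative} we may set $n=t$ in the operators $\cD_1$, $\cD_2$ and $\cR$. Let $B(f_1,f_2)=\langle f_1\ol{f_2}\rangle$, and let $B_0$ be the bilinear form given by the claimed formula. Both forms vanish on pairs of different degrees, in the case of $B$ by rotation invariance. Both satisfy the identities of Proposition~\ref{prop-ward}. For $B_0$ this holds because, by~\eqref{eq-omega}, the ratio $\omega_\lambda/\omega_\kappa$ for $\lambda=\kappa+\square$ is the quotient of the coefficients in~\eqref{eq-lower} and~\eqref{eq-raise}.

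We show that $B'=B-B_0$ vanishes, by induction on the degree. It vanishes in degree $0$. Suppose it vanishes in degree $d$, and let $|\kappa|=d$. For $f$ of degree $d+1$ and $j\ge0$,
\[B'(f,\cD_2^j\cR P_\kappa)=B'(\cD_2^jf,\cR P_\kappa)=B'(\cD_1\cD_2^jf,P_\kappa)=0.\]
The coefficients in~\eqref{eq-raise} are nonzero, since $c\ge0$ and $kt>0$. As $g$ is irrational, different boxes have different values of $c$. So the functions $P_\lambda$ with $\lambda=\kappa+\square$ have distinct $\cD_2$-eigenvalues, and each of them lies in the span of the vectors $\cD_2^j\cR P_\kappa$. Thus $B'(f,P_\lambda)=0$ whenever $|\lambda|=d+1$.
\end{proof}

\subsection{The shift equation}

\begin{proposition}\label{prop-shift}
For $t<0$,
\[\frac{N(t)}{N(t-1)}=\frac{\pi\Gamma(1+g)}{\Gamma(1-g)}\,\frac{\Gamma(1-gt)\,\Gamma(\nu-gt)}{\Gamma(1+g-gt)\,\Gamma(1+g+\nu-gt)}.\]
\end{proposition}

The idea is to force one of the points to the boundary, and to cancel its effect on the others by an antiholomorphic weight. The next lemma expresses this cancellation. For $y\in(0,1)$ and $|z|>\frac12$, let
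\[\Phi(y,z)=\E\Big[\Big(\int(1-y\ol w)^g\,\mathsf K(z,w)\,\cM(dw)\Big)^{t-1}\Big].\]

\begin{lemma}\label{lem-Phi}
The function $\Phi$ is bounded, and $\Phi(y,z)\to N(t-1)$ as $y\to1$ and $z\to1$.
\end{lemma}
\begin{proof}
The integrand has argument in $[-\pi g/2,\pi g/2]$, and its modulus is bounded below on $B_{1/2}(0)$. So the integral has modulus at least a constant times $\cM(B_{1/2}(0))$. This gives boundedness, and a dominating variable for the limits below.

Away from $w=1$ the integrand converges uniformly to $(1-\ol w)^g|1-w|^{-2g}=(1-w)^{-g}$. We check that the contribution of $B_\eps(1)$ is small in probability, uniformly over $z\in B_\eps(1)$. Let $\delta=1-|z|$. Where $|w-z|\ge\delta/2$ we have $\mathsf K(z,w)\le C|w-z|^{-2g}$, so this part has expectation at most $C\eps^{2-2g}$. The remaining part is at most
\[C\delta^{2g}\sup_{B_{\delta/2}(z)}e^{\frac\gamma2\fh}\int_{B_{\delta/2}(z)}|w-z|^{-4g}\cA_h(dw).\]
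By subharmonicity the supremum has expectation at most $C\delta^{-g}$. By (F1), and (F3) with $\beta=\gamma<Q$, the integral is $\delta^{2-2g}$ times a tight random variable. So this part is of order $\delta^{2-g}$ in probability.

It follows that $\Phi(y,z)\to\E[(\int(1-w)^{-g}d\cM)^{t-1}]$. Now $\zeta\mapsto\E[(\int(1-\zeta w)^{-g}d\cM)^{t-1}]$ is holomorphic on $\D$. By rotation invariance it depends only on $|\zeta|$, so it is constant and equal to $N(t-1)$. Letting $\zeta\uparrow1$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-shift}]
Let $\Theta(x)=x(1-x)^{-4}=\sum_{j\ge1}\theta_jx^j$, so that $\theta_j\sim j^3/6$. For $y\in\D$ define
\[H(y)=t\,\E\Big[\Big(\int(1-y\ol w)^g\cM(dw)\Big)^{t-1}\int\Theta(yz)(1-y\ol z)^g\cM(dz)\Big].\]
This is $\langle\sum_i\Theta(yz_i)\rangle_u$ with $u(z)=g\log(1-y\ol z)$, and it is holomorphic in $y$. Let $Y(y)=\sum_j\theta_jj^{-2-2g}y^{2j}$, which is of order $(1-y)^{2g-2}$ as $y\uparrow1$. We compute $\lim_{y\uparrow1}H(y)/Y(y)$ in two ways.

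First we expand at $y=0$. By~\eqref{eq-derivative} and $\prod_i(1-y\ol z_i)^g=\sum_j\ol{Q_{(j)}}\,y^j$, we have $H(y)=\sum_j\theta_jy^{2j}\langle p_j\ol{Q_{(j)}}\rangle$. The coefficient of $P_{(j)}$ in $p_j=m_{(j)}$ is $1$. So Proposition~\ref{prop-orth} gives
\[\langle p_j\ol{Q_{(j)}}\rangle=N(t)\,\omega_{(j)}(t)=N(t)\frac{(-gt)_j(\nu-gt)_j}{(1+g-gt)_j(1+g+\nu-gt)_j},\]
where $(x)_j$ is the rising factorial. By Stirling's formula,
\begin{equation}\label{eq-first}
\lim_{y\uparrow1}\frac{H(y)}{Y(y)}=N(t)\frac{\Gamma(1+g-gt)\Gamma(1+g+\nu-gt)}{\Gamma(-gt)\Gamma(\nu-gt)}.
\end{equation}

Second, the region $|z|\le\frac12$ contributes $O(1)$ to $H(y)$. So by~\eqref{eq-girsanov},
\[H(y)=O(1)+t\int_{|z|>1/2}\Theta(yz)(1-y\ol z)^g(1-|z|^2)^g\,|z|^{2a}\Phi(y,z)\,d^2z.\]
The integral of $|1-yz|^{g-4}(1-|z|^2)^g$ over $\D$ is $O(Y(y))$, and its integral outside any neighborhood of $1$ is $O(1)$. By Lemma~\ref{lem-Phi} we may therefore replace $|z|^{2a}\Phi(y,z)$ by $N(t-1)$, with error $o(Y(y))$. Finally,
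\[\int_\D\Theta(yz)(1-y\ol z)^g(1-|z|^2)^gd^2z=\sum_j\theta_jy^{2j}\frac{(-g)_j}{j!}\,\frac{\pi\,j!\,\Gamma(1+g)}{\Gamma(j+2+g)}\sim\frac{\pi\Gamma(1+g)}{\Gamma(-g)}Y(y).\]
Thus the limit in~\eqref{eq-first} also equals $tN(t-1)\pi\Gamma(1+g)/\Gamma(-g)$. Comparing the two expressions gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-half}]
Suppose $g$ is irrational. The function $N_0$ of~\eqref{eq-N0} satisfies the shift equation of Proposition~\ref{prop-shift}. So $\log N-\log N_0$ is periodic on $(-\infty,0)$. The function $\log N$ is convex, and $(\log N_0)''(t)\to0$ as $t\to-\infty$. Hence this periodic function is convex, and therefore constant. Letting $t\uparrow0$ shows that $N=N_0$. Rational $g$ follows by continuity in $\gamma$; see Section~\ref{subsec-lqg}. This proves (i).

For (ii), let $u_y(z)=2\Re\tau(yz)$ for $y\in[0,1]$, and let $\zeta_j=2\sqrt j\,\tau_j/\gamma$. By the Cameron--Martin formula,
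\[\langle1\rangle_{u_y}=\E\Big[M^t\exp\sum_j\big(y^j(\ol\zeta_j\xi_j+\zeta_j\ol\xi_j)-y^{2j}|\zeta_j|^2\big)\Big].\]
This extends holomorphically to a neighborhood of $|y|\le1$. The Cauchy identity gives $\exp(\sum_jy^j\tau_jp_j)=\sum_\lambda y^{|\lambda|}Q_\lambda[\tau]P_\lambda$. So by~\eqref{eq-derivative} and Proposition~\ref{prop-orth}, the Taylor series at $y=0$ is $N(t)\sum_\lambda y^{2|\lambda|}\omega_\lambda(t)Q_\lambda[\tau]\ol{P_\lambda[\tau]}$. Now set $y=1$.
\end{proof}

\section{Zero boundary values}\label{sec-zero}

\subsection{Removing the harmonic field}

\begin{proposition}\label{prop-neg}
If $g$ is irrational and $t<0$, then $\E[A^t]=N_0(t)\sum_\lambda\omega_\lambda(t)$.
\end{proposition}
\begin{proof}
For $r\in(0,1)$, let $M_r$ be defined like $M$, with each $\xi_j$ replaced by $\sqrt{1-r^{2j}}\,\xi_j$. The law of the new variables has density
\[\prod_{j\ge1}\frac1{1-r^{2j}}\exp\Big(-\frac{r^{2j}|\xi_j|^2}{1-r^{2j}}\Big)=\prod_{j\ge1}\sum_{l\ge0}r^{2jl}L_l(|\xi_j|^2)\]
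with respect to the law of the old ones, where the $L_l$ are the Laguerre polynomials. Expanding the product gives an orthogonal series which converges in $L^2$.

For a standard complex Gaussian $\xi$, integration by parts gives $\E[F\,L_l(|\xi|^2)]=\frac{(-1)^l}{l!}\E[\partial_\xi^l\partial_{\ol\xi}^lF]$. By~\eqref{eq-derivative}, differentiating $M^t$ in $\xi_j$ corresponds to multiplying by $\sqrt{g/j}\,p_j$ inside $\langle\cdot\rangle$. Hence
\[\E[M_r^t]=\sum_{l_1,l_2,\dots}\Big\langle\prod_j\frac1{l_j!}\Big(\frac{k\,r^{2j}p_j\ol p_j}j\Big)^{l_j}\Big\rangle,\]
where the sum is over finitely supported sequences and converges absolutely. We group the terms by $d=\sum_jjl_j$, and use $\Pi(z,\ol z)=\exp(k\sum_jp_j\ol p_j/j)$. By~\eqref{eq-cauchy} and Proposition~\ref{prop-orth},
\[\E[M_r^t]=\sum_{d\ge0}r^{2d}\sum_{|\lambda|=d}\langle Q_\lambda\ol{P_\lambda}\rangle=N_0(t)\sum_\lambda r^{2|\lambda|}\omega_\lambda(t).\]

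Let $r\uparrow1$. All $\omega_\lambda(t)$ are positive, so the right hand side converges by monotone convergence. The modified harmonic field tends to $0$ locally uniformly, in probability. The expected mass of $\{|z|>R\}$ is at most $\int_{|z|>R}\rho_1\,d^2z$ for every $r$. Thus $M_r\to A$ in probability. The negative moments of $M_r$ are bounded uniformly in $r$ by (F2), so $\E[M_r^t]\to\E[A^t]$.
\end{proof}

\subsection{The generalized Mathieu equation}

\begin{proposition}\label{prop-mellin}
For all $g,\nu>0$ and $t<0$, with $s=\nu/g$,
\begin{equation}\label{eq-mellin}
\int_0^\infty W_{g,\nu}(\Lambda)\Lambda^{\frac s2-t-1}d\Lambda=g^{s-2t}\,\Gamma(-t)\Gamma(s-t)\Gamma(1-gt)\Gamma(1+\nu-gt)\sum_\lambda\omega_\lambda(t).
\end{equation}
Moreover $W_{g,\nu}(\Lambda)\ge2K_s(2\sqrt\Lambda/g)/I_\nu(2)$.
\end{proposition}
\begin{proof}
\textbf{Step 1: Expansion in the potential $e^y$.}
The function $\Psi_0(y)=2K_s(2g^{-1}\sqrt\Lambda e^{-gy/2})$ is positive and increasing, and it solves~\eqref{eq-ode} without the term $e^y$. For $j\ge1$ define
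\[\Psi_j(y)=\Psi_0(y)\int_{-\infty}^y\Psi_0(y')^{-2}\int_{-\infty}^{y'}e^{y''}\Psi_0(y'')\Psi_{j-1}(y'')\,dy''\,dy'.\]
Then $\Psi_j''=(\frac{\nu^2}4+\Lambda e^{-gy})\Psi_j+e^y\Psi_{j-1}$. By induction, $0\le\Psi_j\le e^{jy}\Psi_0/(j!)^2$. Hence $\Psi=\sum_j\Psi_j$.

By scaling, $\Psi_j(y)=e^{jy}F_j(\Lambda e^{-gy})$ for functions $F_j$ with $0\le F_j\le F_0$. Let $\wh F_j(t)=\int_0^\infty F_j(x)x^{\frac s2-t-1}dx$. Then $\wh F_0(t)=g^{s-2t}\Gamma(-t)\Gamma(s-t)$, and
\[\int_0^\infty\Psi_j(y)\Lambda^{\frac s2-t-1}d\Lambda=e^{(j+\frac\nu2-gt)y}\wh F_j(t).\]
Integrating the equation for $\Psi_j$ in this way, in the sense of distributions in $y$, gives
\[(j-gt)(j+\nu-gt)\,\wh F_j(t)=\wh F_j(t-1)+\wh F_{j-1}(t).\]

\noindent\textbf{Step 2: Solving the recursion.}
Let $S_j(t)=(1-gt)_j(1+\nu-gt)_j\,\wh F_j(t)/\wh F_0(t)$. Then $S_0=1$, and the recursion becomes
\[S_j(t)=S_{j-1}(t)+\omega_{(j)}(t)\,S_j(t-1).\]
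We iterate this $L$ times in the last term. Since $F_j\le F_0$, we have $S_j(t-L)=O(L^{2j})$. On the other hand $\prod_{i<L}\omega_{(j)}(t-i)=O(L^{-2j(1+1/g)})$. So the remainder tends to $0$, and
\[S_j(t)=\sum_{l\ge0}\Big(\prod_{i<l}\omega_{(j)}(t-i)\Big)S_{j-1}(t-l).\]
By~\eqref{eq-omega}, $\omega_{(\lambda_1,\lambda_2,\dots)}(t)=\omega_{(\lambda_1)}(t)\,\omega_{(\lambda_2,\dots)}(t-1)$. Induction on $j$ now gives $S_j(t)=\sum_{\lambda:\lambda_1\le j}\omega_\lambda(t)$.

\medskip
\noindent\textbf{Step 3: The limit $y\to\infty$.}
Summing over $j$,
\begin{equation}\label{eq-sum-j}
\int_0^\infty\Psi(y)\Lambda^{\frac s2-t-1}d\Lambda=\wh F_0(t)\Gamma(1-gt)\Gamma(1+\nu-gt)\sum_{j\ge0}\frac{S_j(t)\,e^{(j+\frac\nu2-gt)y}}{\Gamma(1+j-gt)\Gamma(1+j+\nu-gt)}.
\end{equation}
Let $I(y)=I_\nu(2e^{y/2})$. Without the factors $S_j(t)$, the last sum is the series for $I(y)$ with its index shifted by $-gt$. By Laplace's method it is asymptotic to $I(y)$ as $y\to\infty$, and any fixed number of terms is negligible. As $S_j(t)$ increases to $\sum_\lambda\omega_\lambda(t)$, the right hand side of~\eqref{eq-sum-j} divided by $I(y)$ converges to the right hand side of~\eqref{eq-mellin}.

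The function $I$ solves~\eqref{eq-ode} with $\Lambda=0$. So $\Psi'I-\Psi I'$ has derivative $\Lambda e^{-gy}\Psi I>0$, and it vanishes at $-\infty$. Thus $\Psi/I$ increases to $W_{g,\nu}(\Lambda)$, and~\eqref{eq-mellin} follows by monotone convergence. Also $W_{g,\nu}(\Lambda)\ge\Psi(0)/I(0)\ge\Psi_0(0)/I(0)$, which is the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-laplace}]
Suppose $g$ is irrational. For $t<0$, integrate both sides of the claimed identity against $\mu^{-t-1}d\mu$. The left hand side gives $\Gamma(-t)\E[A^t]$, which is finite. By Proposition~\ref{prop-mellin} the right hand side gives $\Gamma(-t)N_0(t)\sum_\lambda\omega_\lambda(t)$. These agree by Proposition~\ref{prop-neg}. Two nonnegative continuous functions with the same finite Mellin transform on an interval are equal, so the theorem holds for irrational $g$. Both sides are continuous in $\gamma$, so it holds in general.
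\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-moments}]
For real $t<0$ the claim follows from Theorem~\ref{thm-laplace} and Proposition~\ref{prop-mellin}. Let $t$ range over a compact subset of $\{\Re t<1+1/g\}$, and fix a real $t_0<0$ with $t_0<\min\Re t$. As $x\to+\infty$,
\[\log\Big|\frac{x-gt}{x+1+g-gt}\Big|=-\frac{1+g}x+\frac{(1+g)(\frac{1+g}2-g\Re t)}{x^2}+O(x^{-3}).\]
So for all but finitely many boxes, the modulus of the factor in~\eqref{eq-omega} is at most its value at $t_0$. Hence $|\omega_\lambda(t)|\le C\omega_\lambda(t_0)$ uniformly in $\lambda$, and the series converges absolutely to a holomorphic function.

Therefore $N_0(t)\sum_\lambda\omega_\lambda(t)$ is holomorphic for $\Re t<\min(1/g,s)$. By Landau's theorem, the Mellin transform of a positive measure converges up to the first real singularity of its continuation. So $\E[A^t]$ is finite and given by the formula in this half-plane.
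\end{proof}

\subsection{The critical case}

\begin{proof}[Proof of Corollary~\ref{cor-critical}]
As $\gamma\uparrow2$ we have $g\to1$ and $g^2C_\gamma/(2-\gamma)\to\pi$. By Theorem~\ref{thm-laplace} and the continuity of $W$, for fixed $a\ge0$, with $\nu=a+2$ and $\Lambda=\pi\mu$,
\begin{equation}\label{eq-crit}
\lim_{\gamma\uparrow2}\E\Big[\exp\Big(-\frac\mu{2-\gamma}\int_\D|z|^{2a}d\cA_h\Big)\Big]=\frac{\Lambda^{\nu/2}W_{1,\nu}(\Lambda)}{\Gamma(\nu)\Gamma(1+\nu)}.
\end{equation}
By the lower bound in Proposition~\ref{prop-mellin}, the right hand side is at least
\[\frac{2\Lambda^{\nu/2}K_\nu(2\sqrt\Lambda)}{\Gamma(\nu)}\cdot\frac1{\Gamma(1+\nu)I_\nu(2)},\]
which tends to $1$ as $a\to\infty$. For $a\ge2$ we have $|z|^{2a}\ge\frac1{16}$ on $\{|z|>1-1/a\}$. So no mass of $\cA_h/(2-\gamma)$ escapes to $\partial\D$ as $\gamma\uparrow2$. Together with \cite{APS}, this shows that $\cA_h(\D)/(2-\gamma)\to\cA_h^{\mathrm{crit}}(\D)$ in probability. The first claim is now~\eqref{eq-crit} with $a=0$. The second follows from~\eqref{eq-BL}, with $x_0$ defined by $e^{\sqrt{2\pi}\,x_0}=\pi c_*$.
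\end{proof}

\end{document}
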